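\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}\newcommand{\ba}{\backslash}
\newcommand{\R}{\mathbb R}\newcommand{\bS}{\mathbb S}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sex}{s_{\mathrm{exp}}}\newcommand{\sgr}{s_{\mathrm{grp}}}

\begin{document}

\title[Intersections of limit sets]{Dimension and rigidity of intersections of Fuchsian limit sets}
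\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the intersection of the limit sets of two convex cocompact Fuchsian groups can be. Let $\delta_1,\delta_2$ be their dimensions, and move one of the sets by any orientation-preserving $C^1$ diffeomorphism of the circle. The intersection then has dimension at most $\max\{0,\delta_1+\delta_2-1\}$, unless the groups share a non-elementary subgroup up to conjugacy. Whenever this bound is exceeded, the largest possible dimension is the critical exponent of such a subgroup. This is the analogue for Fuchsian groups of Furstenberg's intersection conjecture, whose affine form was proved by Shmerkin and by Wu. Following Lee and Oh, we turn the problem into one about orbits confined to a convex core. We then classify the measures of positive entropy which these orbits produce.
\end{abstract}

\maketitle
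\tableofcontents

\section{Introduction}

Two sets invariant under unrelated expanding systems should meet in as small a set as their dimensions allow. Furstenberg \cite{Fu} made this principle precise for closed sets $A,B\subset[0,1]$ invariant under multiplication by $2$ and by $3$ modulo one. He conjectured that
$$\dim (A\cap f^{-1}B)\le \max\{0,\dim A+\dim B-1\}$$
for \emph{every} invertible affine map $f$. Shmerkin \cite{Sh} and Wu \cite{Wu} proved this independently.

Both proofs use the linearity of the two systems. When one zooms in on the intersection, the relative slope of the two sets evolves by a rotation, regardless of the point at which one zooms. Limit sets of Fuchsian groups are basic examples of Cantor sets without this structure. Their relative position has three parameters, and its evolution depends on the chosen point.

We show that Furstenberg's principle nevertheless holds for limit sets, and we identify its only obstruction: a common subgroup.

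\medskip

Let $G=\operatorname{PSL}_2(\R)$, acting on the hyperbolic plane and on its boundary circle $\bS$. For a discrete subgroup $\Ga<G$, let $\delta(\Ga)$ be its critical exponent. Our standing assumption is that
$$\text{$\Ga_1,\Ga_2<G$ are non-elementary, convex cocompact and of infinite covolume.}$$
The limit set $\La_i$ of $\Ga_i$ is then an Ahlfors regular Cantor set of dimension $\delta_i=\delta(\Ga_i)\in(0,1)$ \cite{Su}. The two groups need not lie in a common discrete group.

\subsection*{Dimension of intersections}
Set
$$\sex=\max\{0,\delta_1+\delta_2-1\},\qquad
\sgr=\sup_{g\in G}\delta(\Ga_1\cap g^{-1}\Ga_2g).$$
The first number is the expected dimension of an intersection. The second measures the intersections that come from common subgroups.

The Assouad dimension $\dim_A E$ is the infimum of those $t$ for which every subset of $E$ of diameter at most $R$ can be covered by $O((R/r)^t)$ balls of radius $r$, uniformly in $0<r<R$. It bounds the Hausdorff dimension $\dim_H E$ and the upper box dimension from above.

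\begin{theorem}[Dimension]\label{main}
For every orientation-preserving $C^1$ diffeomorphism $f$ of $\bS$,
$$\dim_A(\La_1\cap f^{-1}\La_2)\le\max\{\sex,\sgr\}.$$
The bound is attained: there is $g\in G$ with $\dim_H(\La_1\cap g^{-1}\La_2)=\max\{\sex,\sgr\}$.
\end{theorem}

\subsection*{Rigidity of large intersections}
An intersection which is larger than expected forces an algebraic relation between the groups.

\begin{theorem}[Rigidity]\label{rigid}
Suppose that $\dim_A(\La_1\cap f^{-1}\La_2)>\sex$ for some $f$ as above. Then there is $g\in G$ such that $\Ga_1\cap g^{-1}\Ga_2g$ is non-elementary and
$$\delta(\Ga_1\cap g^{-1}\Ga_2g)=\sgr\ge \dim_A(\La_1\cap f^{-1}\La_2).$$
\end{theorem}

This alternative does occur, for instance when $\Ga_1=\Ga_2$.

\subsection*{Transversality}
The hypothesis of the next statement plays the role of the irrationality of $\log2/\log3$.

\begin{cor}\label{trans}
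Suppose that no hyperbolic element of $\Ga_1$ has the same translation length as an element of $\Ga_2$. Then for every $C^1$ diffeomorphism $f$ of $\bS$,
$$\dim_A(\La_1\cap f^{-1}\La_2)\le\max\{0,\delta_1+\delta_2-1\}.$$
\end{cor}

In particular, if also $\delta_1+\delta_2\le1$, then all these intersections have dimension zero.

\begin{rmk}
Marstrand's slicing theorem \cite{Ma} gives the expected bound on Hausdorff dimension for almost every affine $f$. Sums and projections of non-linear Cantor sets were treated by Moreira \cite{Mo} and Hochman--Shmerkin \cite{HS}. When $\Ga_1$ and $\Ga_2$ lie in one discrete group, Susskind--Swarup \cite{SS} identify $\La_1\cap\La_2$ with the limit set of $\Ga_1\cap\Ga_2$. To our knowledge, the expected bound was not previously known for all $f\in G$ for any pair of groups as above.
\end{rmk}

\begin{rmk}
Theorem \ref{main} computes the largest intersection over all relative positions. We do not claim that an individual intersection $\La_1\cap g^{-1}\La_2$ is controlled by the subgroup belonging to the same $g$. We also do not treat groups with cusps, or higher dimensions.
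\end{rmk}

\subsection*{On the proof}
The strategy comes from Lee and Oh \cite{LO}. They show that the maximal round spheres in the limit set of a geometrically finite group of infinite covolume form finitely many closed orbits. A sphere in the limit set gives an orbit in $\Ga\ba G$ that stays over the convex core. Averages along this orbit lose no mass, although $\Ga\ba G$ has infinite volume. Ratner's classification of invariant probability measures, which holds for every discrete $\Ga$, then applies.

We replace the sphere by a piece of a second limit set. A point of the intersection gives a path in $\Ga_2\ba G$, with steps in $\Ga_1$, that stays over the convex core of $\Ga_2$. A large intersection thus produces a stationary process with positive entropy. No unipotent flow preserves this process, so we need a substitute for Ratner's theorem.

\begin{theorem}[Theorem \ref{class}]\label{intro}
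Let $\Ga<G$ be discrete. Let $(z_n)$ be an ergodic stationary process in a compact subset of $\Ga\ba G$, whose steps spell a reduced word in a Schottky group. Suppose that the future steps have positive entropy rate given $z_0$. Then the law of $z_0$ has an atom or has entropy dimension $3$.
\end{theorem}

An atom gives a common subgroup, and dimension $3$ gives the bound $\delta_1+\delta_2-1$.

For random walks with independent steps, stronger classifications are due to Benoist--Quint \cite{BQ} and Eskin--Lindenstrauss \cite{EL}. Here the steps may depend on the position in an arbitrary way. We compare the entropy $h^+$ of the future with the entropy $h^-$ of the past, both given $z_0$. Their difference dominates a quantity measuring linear projections of the law of $z_0$ at small scales. Time reversal forces $h^+=h^-$, and Bourgain's projection theorem then excludes intermediate dimensions.

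Several ingredients have known sources. The passage from intersections to stationary processes goes back to \cite{Fu} and is central in \cite{Wu}. The entropy comparison is in the spirit of Ledrappier--Young \cite{LY}, and it uses the local entropy averages of \cite{HS}. Bourgain's theorem was used to increase dimension under random matrices in \cite{BFLM}. Our use of it on the adjoint representation is closest to the multislicing method of B\'enard--He \cite{BH}.

\subsection*{Organization}
\begin{itemize}
\item Section \ref{s2} collects facts on Schottky groups and the adjoint action.
\item Section \ref{s3} passes from intersections to processes confined to the convex core.
\item Section \ref{s4} contains the projection estimates.
\item Section \ref{s5} proves the classification theorem.
\item Section \ref{s6} deduces Theorems \ref{main} and \ref{rigid} and Corollary \ref{trans}.
\end{itemize}

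\section{Schottky groups and the adjoint action}\label{s2}

In this section we fix notation and describe how a long word distorts the Lie algebra $\fg$ of $G$. Logarithms and entropies are in base $2$. Implied constants may depend on the groups and on the compact sets fixed below.

Let $o=i$ in the upper half-plane, and put $\ell(g)=d(o,go)/\ln2$. For $\theta\in\bS$, let $\mathsf r_\theta$ be the rotation about $o$ taking $\infty$ to $\theta$. Define linear forms $p_\theta,q_\theta,r_\theta$ on $\fg$ and a nilpotent element $n_\theta$ by
$$\Ad(\mathsf r_\theta)^{-1}v=\begin{pmatrix}q_\theta(v)&r_\theta(v)\\ p_\theta(v)&-q_\theta(v)\end{pmatrix},
\qquad n_\theta=\Ad(\mathsf r_\theta)\begin{pmatrix}0&1\\0&0\end{pmatrix}.$$
The kernel of $(p_\theta,q_\theta)$ is $\R n_\theta$. The group $\exp(\R n_\theta)$ consists of the elements fixing $\theta$ with derivative one.

\begin{lem}\label{trig}
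\begin{enumerate}
\item If $\|v\|=1$, the set $\{\theta:|p_\theta(v)|\le\e\}$ lies in two arcs of length $O(\e^{1/2})$.
\item If $\theta_1,\theta_2,\theta_3$ are $\e$-separated, then $(p_{\theta_i})$ is a basis of $\fg^*$ and $(n_{\theta_i})$ is a basis of $\fg$. The changes of basis and their inverses have norm $O(\e^{-3})$.
\end{enumerate}
\end{lem}
\begin{proof}
The map sending $v$ to the function $\theta\mapsto p_\theta(v)=\operatorname{tr}(vn_\theta)$ identifies $\fg$ with the trigonometric polynomials of degree at most one. Such a polynomial of norm one takes each value at most twice, and its $2$-jet is bounded away from zero. This gives (1). Part (2) follows from the Vandermonde determinant.
\end{proof}

\subsection*{Reduced words}
Let $\Delta<G$ be a non-elementary Schottky group, with limit set $\La_\Delta$ and the usual symmetric set of free generators. Points of $\La_\Delta$ correspond to infinite reduced words. For a reduced word $\ga$ of length $|\ga|$, the \emph{cylinder} $[\ga]$ consists of the limit points whose word begins with $\ga$.

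\begin{lem}\label{sch}
Let $\ga$ be a non-empty reduced word.
\begin{enumerate}
\item We have $\ell(\ga)\asymp|\ga|$. If $\ga\ga'$ is reduced, then $\ell(\ga\ga')=\ell(\ga)+\ell(\ga')+O(1)$.
\item We have $\operatorname{diam}[\ga]\lesssim2^{-\ell(\ga)}\lesssim\operatorname{dist}([\ga],\La_\Delta-[\ga])$.
\item If $\theta\in[\ga]$, then $\ga o$ is within a fixed distance $R_0$ of the ray $[o,\theta)$, and
\begin{equation}\label{box}
\|\Ad(\ga^{-1})v\|\asymp2^{\ell(\ga)}|p_\theta(v)|+|q_\theta(v)|+2^{-\ell(\ga)}|r_\theta(v)|.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Everything except \eqref{box} is standard Schottky geometry; see \cite[Chapter 15]{Bor}. Since $\ga o$ is near $[o,\theta)$, we can write
$$\ga=\mathsf r_\theta\operatorname{diag}(2^{\ell(\ga)/2},2^{-\ell(\ga)/2})\,c$$
with $c$ in a fixed compact set. This gives \eqref{box}.
\end{proof}

\section{Orbits confined to the convex core}\label{s3}

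The aim of this section is to turn a large intersection into a stationary process with large entropy.

\subsection*{Confined processes}
Let $\Ga<G$ be discrete and let $\cK\subset\Ga\ba G$ be compact.

\begin{Def}
A \emph{confined process} is a stationary sequence $(z_n,a_n)_{n\in\mathbb Z}$, where $z_n\in\cK$ and $a_n$ is a generator of $\Delta$, such that
$$z_n=z_{n-1}a_n\quad\text{and}\quad a_{n+1}\ne a_n^{-1}.$$
\end{Def}

Write $\ga_n=a_1\cdots a_n$, and let $\theta\in\La_\Delta$ be the point with word $a_1a_2\cdots$. Put
$$h^+=\lim\frac{H(\ga_n\mid z_0)}n,\qquad
h^-=\lim\frac{H(\ga_n\mid z_n)}n,\qquad
\chi=\lim\frac{\E\,\ell(\ga_n)}n>0.$$
By the chain rule,
$$h^+=H(a_1\mid z_0,a_0,a_{-1},\dots),\qquad h^-=H(a_1\mid z_1,a_2,a_3,\dots).$$
The reversed process $(z_{-n},a_{1-n}^{-1})$ is confined as well, and reversal exchanges $h^+$ and $h^-$.

For an ergodic process, Breiman's argument \cite{Br} and Kingman's theorem give, almost surely,
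\begin{equation}\label{smb}
-\tfrac1n\log\bP(\ga_n\mid z_0)\to h^+,\qquad \tfrac1n\ell(\ga_n)\to\chi.
\end{equation}
Here $\bP(\ga_n\mid z_0)$ is the conditional probability of the word which actually occurs. Let $\theta^{(N)}$ denote the dyadic arc of generation $N$ containing $\theta$.

\begin{lem}\label{dir}
Consider an ergodic confined process with $h^+>0$.
\begin{enumerate}
\item For each $\eta>0$ there are $C,\kappa>0$ and an event $\Omega$ with $\bP(\Omega)\ge1-\eta$ such that, almost surely, every arc $I$ satisfies
$$\bP(\{\theta\in I\}\cap\Omega\mid z_0)\le C|I|^\kappa.$$
\item We have $H(\theta^{(N)}\mid z_0)\ge(h^+/\chi)N-o(N)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $\Omega$ be the event that $\bP(\ga_n\mid z_0)\le2^{-nh^+/2}$ for all $n\ge n_0$, with $n_0$ large. By Lemma \ref{sch}, a short arc $I$ meets $\La_\Delta$ within a single cylinder of word length $\gtrsim\log(1/|I|)$.

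For (2), take $n=\lfloor(1-\e)N/\chi\rfloor$. With probability tending to one we have $\ell(\ga_n)\le N$. In that case $\theta^{(N)}$ leaves $O(1)$ choices for $\ga_n$, by Lemma \ref{sch}(2). Hence $H(\ga_n\mid z_0)\le H(\theta^{(N)}\mid z_0)+o(N)$. Let $\e\to0$.
\end{proof}

\subsection*{From intersections to confined paths}
For the rest of this section, $\Ga=\Ga_2$ and $\Delta$ is a Schottky subgroup of finite index in $\Ga_1$, so that $\La_\Delta=\La_1$. Any torsion-free subgroup of finite index will do \cite[Chapter 15]{Bor}. We take
$$\cK=\{\Ga g: d(go,\operatorname{hull}\La_2)\le R_0+3\}.$$
This set is compact because $\Ga_2$ is convex cocompact.

For $z\in\cK$, let $W_n(z)$ be the set of reduced words $a_1\cdots a_n$ with $za_1\cdots a_j\in\cK$ for all $j\le n$. Put
$$Z_n(t)=\sup_{z\in\cK}\sum_{\ga\in W_n(z)}2^{-t\ell(\ga)}.$$

\begin{prop}[Confinement]\label{cover}
There is $\e_0>0$ with the following property. If $Z_n(t)\le\e_0$ for some $n\ge1$ and $t\in(0,1]$, then $\dim_A(\La_1\cap f^{-1}\La_2)\le t$ for every orientation-preserving $C^1$ diffeomorphism $f$.
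\end{prop}
\begin{proof}
Put $E=\La_1\cap f^{-1}\La_2$. Let $\ga$ be a long word such that $[\ga]$ meets $E$. Choose $g\in G$ with the same value and derivative as $f$ at a point of $[\ga]$. We can take $g$ in a compact set depending only on $f$. Then $f$ and $g$ differ by $o(2^{-\ell(\ga)})$ on $[\ga]$, uniformly as $|\ga|\to\infty$.

Suppose that $\ga\ga'$ is reduced, $|\ga'|\le n$, and $\theta\in[\ga\ga']\cap E$. The point $g\ga\ga'o$ is within $R_0$ of a point $x\in[go,g\theta)$ with $d(o,x)/\ln2=\ell(\ga)+O_{f,n}(1)$. If $|\ga|$ is large enough, then $x$ is within $1$ of $[o,g\theta)$ and within $2$ of $[o,f\theta)$. Since $f\theta\in\La_2$, it is within $3$ of $\operatorname{hull}\La_2$. Thus $\Ga g\ga\ga'\in\cK$.

So every extension $\ga'$ of length $n$ for which $[\ga\ga']$ meets $E$ belongs to $W_n(\Ga g\ga)$. By Lemma \ref{sch}(1), the sum over these extensions satisfies
$$\sum2^{-t\ell(\ga\ga')}\le CZ_n(t)\,2^{-t\ell(\ga)}\le2^{-t\ell(\ga)},$$
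provided that $\e_0\le1/C$.

Now subdivide $[\ga]$ repeatedly, $n$ letters at a time, and discard the cylinders which miss $E$. Stop on each branch as soon as $2^{-\ell}\le r$. The sum of $2^{-t\ell}$ never increases, and each final cylinder has $2^{-\ell}\asymp_n r$. Hence $E\cap[\ga]$ is covered by $O_n((2^{-\ell(\ga)}/r)^t)$ balls of radius $r$. Finally, by Lemma \ref{sch}, a short arc of length $R$ meets $\La_1$ within one cylinder with $2^{-\ell(\ga)}\asymp R$.
\end{proof}

\subsection*{From confined paths to processes}
The next proof follows Misiurewicz's proof of the variational principle. Confinement is what prevents the escape of mass.

\begin{prop}\label{var}
If $t>0$ and $Z_n(t)\not\to0$, then there is an ergodic confined process with $h^+\ge t\chi$.
\end{prop}
\begin{proof}
For infinitely many $n$ there is $z\in\cK$ for which the sum defining $Z_n(t)$ is at least a fixed $c>0$. Choose $\ga=a_1\cdots a_n\in W_n(z)$ at random, with probability proportional to $2^{-t\ell(\ga)}$. Then $H(\ga)\ge t\,\E\ell(\ga)+\log c$.

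Put $z_j=za_1\cdots a_j$, which is a function of the first $j$ letters. Fix $k$, cut $\ga$ into blocks of length $k$, and average over the $k$ ways of doing so. The chain rule and Lemma \ref{sch}(1) give
$$\sum_{j=0}^{n-k}H(a_{j+1}\cdots a_{j+k}\mid z_j)\ge
\sum_{j=0}^{n-k}\bigl(t\,\E\ell(a_{j+1}\cdots a_{j+k})-C\bigr)-O_k(1),$$
where $C$ does not depend on $k$.

View the path from a uniformly chosen time $j$, and take a weak limit along a subsequence of $n$. Since $\cK$ is compact, the limit is a probability measure, and it defines a confined process. The quantity $H(\ga_k\mid z_0)$ is concave and upper semicontinuous in the joint law of $(z_0,\ga_k)$. Therefore the limit satisfies $H(\ga_k\mid z_0)\ge t\,\E\ell(\ga_k)-C$ for every $k$, and so $h^+\ge t\chi$.

Invariant events are measurable with respect to $(z_0,a_0,a_{-1},\dots)$, modulo null sets. Hence $h^+$, like $\chi$, is the average of its values on the ergodic components. Some component satisfies $h^+\ge t\chi$.
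\end{proof}

\section{Projections of measures on the Lie algebra}\label{s4}

In this section $\sigma$ denotes a probability measure on a fixed ball in $\fg$. We write $H_L$ for entropy with respect to dyadic cubes of side $2^{-L}$. Define the \emph{gain} of $\sigma$ in the direction $\theta$ by
$$\cG_L(\sigma,\theta)=\frac1L\Bigl(H_L(p_\theta\sigma)+H_L((p_\theta,q_\theta)\sigma)-H_L(\sigma)\Bigr).$$
It is uniformly bounded. We show that it is almost non-negative in most directions, and that it is positive for measures of intermediate dimension.

\begin{lem}\label{sub}
For each $\sigma$ there are four arcs of length $2^{1-\sqrt L}$ outside which
$$H_L(p_\theta\sigma)\ge\tfrac13H_L(\sigma)-C\sqrt L,\qquad
H_L((p_\theta,q_\theta)\sigma)\ge\tfrac23H_L(\sigma)-C\sqrt L.$$
In particular, $\cG_L(\sigma,\theta)\ge-2C/\sqrt L$ outside these arcs.
\end{lem}
\begin{proof}
Let $\theta_1,\theta_2,\theta_3$ be $2^{-\sqrt L}$-separated. By Lemma \ref{trig}(2) and subadditivity,
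$$H_L(\sigma)\le\sum_iH_L(p_{\theta_i}\sigma)+O(\sqrt L).$$
Next write $v=\sum x_in_{\theta_i}$. The projection $(p_{\theta_i},q_{\theta_i})$ determines the two coordinates other than $x_i$, with a loss of $O(\sqrt L)$ bits. Shearer's inequality
$$2H(x_1,x_2,x_3)\le H(x_1,x_2)+H(x_2,x_3)+H(x_1,x_3)$$
therefore gives $2H_L(\sigma)\le\sum_iH_L((p_{\theta_i},q_{\theta_i})\sigma)+O(\sqrt L)$.

So, for large $C$, neither inequality of the lemma fails at three separated points. Each set of failure lies in two arcs.
\end{proof}

For a strict gain we use the discretized projection theorem. Let $\mathcal N(A)$ be the least number of balls of radius $2^{-L}$ needed to cover $A$.

\begin{theorem}[Bourgain \cite{Bo}; He {\cite[Theorem 1]{He}}]\label{bourgain}
For $0<\alpha<3$ and $\kappa>0$ there is $\e>0$ such that the following holds for all large $L$. Let $A$ be a subset of the unit ball of $\R^3$ with $\mathcal N(A)\ge2^{(\alpha-\e)L}$. Let $\nu$ be a probability measure on the unit sphere. Suppose that for all $r\ge2^{-L}$, all points $x$ and all unit vectors $v$,
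$$\mathcal N(A\cap B(x,r))\le2^{\e L}r^\kappa\mathcal N(A),\qquad
\nu\{u:|\langle u,v\rangle|\le r\}\le2^{\e L}r^\kappa.$$
Then every $u$ in a set of $\nu$-measure at least $1-2^{-\e L}$ has the following property. If $A'\subset A$ and $\mathcal N(A')\ge2^{-\e L}\mathcal N(A)$, then $\mathcal N(\langle u,A'\rangle)\ge2^{(\alpha/3+\e)L}$.
\end{theorem}

We apply this with $\mathcal N(A)=2^{\alpha L}$ and $\alpha$ in a compact subinterval of $(0,3)$. A finite covering of that interval shows that a single $\e$ works.

In the next lemma, $\sigma$ is carried by a set partitioned into \emph{cells}. The cells have diameter $O(2^{-L})$, and each ball of radius $2^{-L}$ meets $O(1)$ of them.

\begin{lem}\label{super}
For each $c\in(0,1)$ there is $\e>0$ such that the following holds for all large $L$. Let $A$ be a union of cells and $\rho$ a probability measure on $\bS$. Suppose that
\begin{enumerate}
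\item $\sigma(A)\ge c$, and each cell in $A$ has mass at least $2^{-(3-c)L}$;
\item $\sigma(A\cap B(x,r))\le c^{-1}r^c$ for all $x$ and all $r\ge2^{-L}$;
\item $\rho(I)\le c^{-1}|I|^c$ for all arcs $I$.
\end{enumerate}
Then $\int\cG_L(\sigma,\theta)\,d\rho(\theta)\ge\e$.
\end{lem}
\begin{proof}
Sort the cells of $A$ into $O(L)$ classes, so that masses within a class differ by a factor of at most two. Let the complement of $A$ be one more class. Write $\sigma=\sum m_i\sigma_i$, where $\sigma_i$ is the normalized restriction to the $i$-th class. Entropy is concave, and it is convex up to an error $O(\log L)$. Hence
$$\cG_L(\sigma,\theta)\ge\sum m_i\,\cG_L(\sigma_i,\theta)-o(1).$$
By Lemma \ref{sub} and (3), $\int\cG_L(\sigma_i,\theta)\,d\rho\ge-o(1)$ uniformly in $i$. The classes $A_i\subset A$ with $m_i\ge L^{-2}$ have total mass at least $c-o(1)$. It suffices to obtain a uniform gain for each of them.

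Write $\mathcal N(A_i)=2^{\alpha L}$, so that $H_L(\sigma_i)=\alpha L+O(1)$. By (1) and (2), for large $L$ we have $c/2\le\alpha\le3-c/2$ and
$$\mathcal N(A_i\cap B(x,r))\le O_c(L^2)\,r^c\,\mathcal N(A_i).$$
By (3) and Lemma \ref{trig}(1), $\rho\{\theta:|p_\theta(v)|\le r\}=O_c(r^{c/2})$ for unit vectors $v$. So Theorem \ref{bourgain} applies to $A_i$ and the forms $p_\theta$, after a fixed rescaling. Let $\e_1$ be the constant it gives, and let $\theta$ be a direction for which its conclusion holds.

Fewer than $2^{(\alpha/3+\e_1/2)L}$ dyadic intervals of length $2^{-L}$ have $p_\theta\sigma_i$-mass exceeding $2^{-(\alpha/3+\e_1/2)L}$. By the theorem, their preimage in $A_i$ has covering number less than $2^{-\e_1L}\mathcal N(A_i)$. Its $\sigma_i$-mass is therefore $O(2^{-\e_1L})$. It follows that
$$H_L(p_\theta\sigma_i)\ge(\alpha/3+\e_1/2)L-O(1).$$
Together with the second inequality of Lemma \ref{sub}, this gives $\cG_L(\sigma_i,\theta)\ge\e_1/2-o(1)$ outside a set of $\rho$-measure $o(1)$.
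\end{proof}

\section{Classification of confined processes}\label{s5}

In this section $\Ga<G$ is any discrete subgroup and $\cK\subset\Ga\ba G$ is any compact set. We fix an ergodic confined process.

Choose a Borel section of $G\to\Ga\ba G$ over $\cK$ with relatively compact image. Let $g_n$ be the lift of $z_n$, and let $m$ be the law of $g_0$. Embed $G$ in $\R^9$ by $\Ad$. Let $\cP_k$ be the partition of the image of the section by dyadic cubes of side $2^{-k}$.

\begin{theorem}\label{class}
If $h^+>0$, then either $m$ has an atom, or
$$\lim_{N\to\infty}\frac1NH(m,\cP_N)=3.$$
\end{theorem}

Define $b_n\in\Ga$ by
\begin{equation}\label{step}
g_n=b_n^{-1}g_{n-1}a_n.
\end{equation}
Since $\Ga$ is discrete, the symbols $w_n=(a_n,b_n)$ take finitely many values. Let $h$ be the entropy rate of $(w_n)$. Given $w_n$, each of $g_{n-1}$ and $g_n$ determines the other. Given either of them, $a_n$ determines $w_n$. Hence, for $w=(w_1,\dots,w_n)$,
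\begin{equation}\label{same}
H(w\mid g_0)=H(\ga_n\mid z_0),\qquad H(w\mid g_n)=H(\ga_n\mid z_n).
\end{equation}
In particular $h\ge h^\pm$. We first show that $h^+=h^-$. We then treat the cases $h=h^-$ and $h>h^-$ separately.

\subsection*{Balance of entropy}
For each $Q\in\cP_k$ choose a point $g_Q\in Q$. Let $\mu$ be a probability measure with $\mu(Q)>0$. Its \emph{component} on $Q$ is the law of $2^k\log(g_Q^{-1}g)\in\fg$, where $g$ has law $\mu$ conditioned on $Q$. This is defined for large $k$, and only large $k$ will matter.

Let $\sigma_k$ be the component of $m$ on the atom $\cP_k(g_0)$. Set
$$\overline\cG_L=\limsup_{N\to\infty}\frac1N\sum_{k\le N}\E\,\cG_L(\sigma_k,\theta).$$

\begin{prop}\label{balance}
For every $L\ge1$, we have $h^--h^+\ge\chi\,\overline\cG_L-O(1/L)$.
\end{prop}
\begin{proof}
Fix $n$ and put $w=(w_1,\dots,w_n)$. Since $g_0$ and $g_n$ have the same law,
\begin{equation}\label{ident}
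H(\cP_k(g_n)\mid w)-H(\cP_k(g_0)\mid w)=H(w\mid\cP_k(g_n))-H(w\mid\cP_k(g_0)).
\end{equation}
As $k\to\infty$, the right side tends to $H(\ga_n\mid z_n)-H(\ga_n\mid z_0)$, by \eqref{same}. We bound the left side from below.

Condition on one value of $w$. Let $\mu$ be the conditional law of $g_0$, and let $\ga=\ga_n$. Choose $\theta_\ga\in[\ga]$, and abbreviate $p=p_{\theta_\ga}$ and $q=q_{\theta_\ga}$. Put $D=L\lfloor\ell(\ga)/L\rfloor$, and take $k$ large compared with $D+L$.

Let $Q=\cP_{k-D}(g_0)$ and $v=\log(g_Q^{-1}g_0)$. Define discrete random variables $Y_j$ as follows.
\begin{itemize}
\item For $-D\le j\le0$, $Y_j$ records $Q$ and the dyadic square of side $2^{-k-j}$ containing $(p(v),q(v))$.
\item For $0<j\le D$, $Y_j$ records $Y_0$ and the dyadic interval of length $2^{-k-j}$ containing $p(v)$.
\end{itemize}
A change of the base point of these logarithmic coordinates, by a distance $O(2^{-k+D})$, acts as a translation up to an error $O(2^{-2(k-D)})$. This error is below all the scales involved.

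If $g_0$ is replaced by $g_0\exp u$, then $g_n$ is replaced by $g_n\exp(\Ad(\ga^{-1})u)$. By \eqref{box}, the atom $\cP_k(g_n)$ therefore leaves only $2^{O(L)}$ choices for $Y_D$. Thus
$$H(\cP_k(g_n))\ge H(Y_D)-O(L).$$

For each level $l$, let $e_1(l)$, $e_2(l)$, $e_3(l)$ be the $\mu$-averages of $H_L(p\sigma)$, $H_L((p,q)\sigma)$, $H_L(\sigma)$ over the components $\sigma$ of $\mu$ at level $l$. The atom $\cP_{k+j}(g_0)$ leaves $O(1)$ choices for $Y_j$. Hence, when $L$ divides $j$,
$$H(Y_{j+L}\mid Y_j)\ge H(Y_{j+L}\mid\cP_{k+j}(g_0))-O(1)\ge
\begin{cases}e_2(k+j)-O(1),&j<0,\\ e_1(k+j)-O(1),&j\ge0.\end{cases}$$
Also $H(\cP_{l+L}(g_0)\mid\cP_l(g_0))=e_3(l)+O(1)$. Apply the chain rule to $Y_D$ and to $\cP_k(g_0)$, starting in both cases from $\cP_{k-D}(g_0)$. This gives
\begin{multline*}
H(\cP_k(g_n))-H(\cP_k(g_0))\\
\ge\sum_{0\le i<D/L}\bigl((e_2-e_3)(k-D+iL)+e_1(k+iL)\bigr)-O(D/L+L).
\end{multline*}
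Now average over $k\le N$. The shifts of level cost $o(1)$ as $N\to\infty$. The sum then becomes $D$ times the average of $\cG_L(\sigma,\theta_\ga)$ over the components $\sigma$ of $\mu$ at levels up to $N$.

The measure $\mu$ has a bounded density $\varphi$ with respect to $m$. The $\mu$-average of the total variation distance between the components of $\mu$ and of $m$ at level $k$ is at most
$$\int\bigl|\varphi-\E_m[\varphi\mid\cP_k]\bigr|\,dm,$$
which tends to zero. So we may replace the components of $\mu$ by $\sigma_k$. For large $n$ we have $|\theta-\theta_\ga|\le2^{-L}$. So we may also replace $\theta_\ga$ by $\theta$, changing $\cG_L$ by $O(1/L)$.

Average over the finitely many values of $w$ and use \eqref{ident}. We obtain
$$H(\ga_n\mid z_n)-H(\ga_n\mid z_0)\ge
\limsup_{N\to\infty}\frac1N\sum_{k\le N}\E\bigl[D\,\cG_L(\sigma_k,\theta)\bigr]-O(n/L+L).$$
Divide by $n$ and let $n\to\infty$. Since $D/n\to\chi$ in $L^1$ and $\cG_L$ is bounded, the proposition follows.
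\end{proof}

\begin{cor}\label{equal}
Suppose that $h^+>0$. Then
\begin{equation}\label{neg}
\sup_k\E\max\{-\cG_L(\sigma_k,\theta),0\}\to0\quad\text{as }L\to\infty.
\end{equation}
Moreover, $h^-=h^+$ and $\overline\cG_L\le O(1/L)$.
\end{cor}
\begin{proof}
The four arcs attached to $\sigma_k$ by Lemma \ref{sub} are determined by $z_0$. By Lemma \ref{dir}(1), the probability that $\theta$ lies in them tends to zero, uniformly in $k$. This proves \eqref{neg}.

Proposition \ref{balance} now gives $h^-\ge h^+>0$. The same argument therefore applies to the reversed process, and gives $h^+\ge h^-$. The last assertion follows from Proposition \ref{balance}.
\end{proof}

\subsection*{The atomic case}
Two distinct positions with a common itinerary must separate in the future and also in the past. The next proof plays these two facts against each other.

\begin{prop}\label{atom}
If $h=h^+=h^->0$, then $m$ has an atom.
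\end{prop}
\begin{proof}
Let $w=(w_1,\dots,w_n)$. By \eqref{same}, the mutual informations $I(w;g_0)$ and $I(w;g_n)$ are $o(n)$. Let $(g_0',g_n')$ be a copy of $(g_0,g_n)$ which is conditionally independent of it given $w$. Then
\begin{equation}\label{info}
I(w;g_0,g_0')\le2I(w;g_0)=o(n),
\end{equation}
and the same holds at time $n$.

Suppose that $m$ has no atoms. Then $g_0\ne g_0'$ almost surely. For $j=0,n$, let $v_j$ be the traceless part of a lift of $g_j^{-1}g_j'$ to $\operatorname{SL}_2(\R)$. These vectors are non-zero, and $v_n=\pm\Ad(\ga_n^{-1})v_0$ by \eqref{step}.

Let $E$ be the event that $\|v_n\|\le\|v_0\|$. On $E$, the estimate \eqref{box} gives $|p_\theta(v_0)|\lesssim2^{-\ell(\ga_n)}\|v_0\|$. By Lemma \ref{trig}(1), $\theta$ then lies in one of two arcs of length $O(2^{-n/C})$ determined by $(g_0,g_0')$. Put $n'=\lfloor cn\rfloor$, where $c>0$ is small. For large $n$, each of these arcs meets at most one cylinder of word length $n'$. So on $E$, the prefix $(w_1,\dots,w_{n'})$ is one of at most two words determined by $(g_0,g_0')$.

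Call a prefix typical if its probability is at most $2^{-n'h/2}$. By the Shannon--McMillan theorem, the prefix is typical with probability tending to one. Let $E'$ be the event that it is typical and is one of the two words above. If the prefix were independent of $(g_0,g_0')$, then $E'$ would have probability at most $2^{1-n'h/2}$. The data processing inequality for relative entropy and \eqref{info} give
$$\bP(E')\,(n'h/2-1)\le I(w;g_0,g_0')+1=o(n).$$
Hence $\bP(E)\to0$.

The same argument for the reversed process shows that $\bP(\|v_0\|\le\|v_n\|)\to0$. But one of the two events always occurs, which is a contradiction.
\end{proof}

\subsection*{Non-concentration at most scales}
Given $j\ge1$, call a level $k$ \emph{slow} for $g$ if
$$m(\cP_{k+j}(g))>\tfrac12m(\cP_k(g)).$$

\begin{prop}\label{slow}
Suppose that $h>h^-$. For every $\eta>0$ there is $j$ such that, for all $N\ge1$,
$$\sum_{k=1}^N\bP(\text{$k$ is slow for $g_0$})\le\eta N.$$
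\end{prop}
\begin{proof}
Let $\cF_n$ be the $\sigma$-algebra generated by $w_{n+1},w_{n+2},\dots$. Let $\lambda_n$ be the conditional law of $g_n$ given $\cF_n$, and let $\theta_n$ be the point with word $a_{n+1}a_{n+2}\cdots$.

\smallskip\noindent\emph{Step 1: $\lambda_n$ is carried by one coset of $\exp(\R n_{\theta_n})$.}
By \eqref{step} and the boundedness of the lifts,
$$g_n\theta_n=\lim_{i\to\infty}b_{n+1}\cdots b_{n+i}\,o.$$
So $g_n\theta_n$ is $\cF_n$-measurable. Put $\tau_n=\log|g_n'(\theta_n)|$, the derivative being taken in the round metric. Differentiating $g_{n-1}a_n=b_ng_n$ at $\theta_n$ shows that $\tau_n-\tau_{n-1}$ is $\cF_{n-1}$-measurable. The sequence $\tau_n$ is bounded and ergodic, so
$$\tau_0=\E\tau_0-\lim_{N\to\infty}\frac1N\sum_{n=1}^N(\tau_n-\tau_0).$$
Thus $\cF_n$ determines both the value and the derivative of $g_n$ at $\theta_n$, which proves the claim.

\smallskip\noindent\emph{Step 2: $\lambda_n$ has no atoms, almost surely.}
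Put $u_n=\lambda_n(\{g_n\})$. Computing in two ways the probability of the observed pair $(w_1,g_1)$ given $\cF_1$, we get
$$\bP(w_1\mid\cF_1)\,u_0=u_1\,\bP(w_1\mid g_1,\cF_1).$$
So the event $\{u_0>0\}$ is invariant. If it has probability one, then $\log u_0-\log u_1$ is integrable with mean $h-h^->0$. This is impossible, because an integrable measurable coboundary has mean zero. Hence $u_0=0$ almost surely.

\smallskip\noindent\emph{Step 3: slow levels are rare.}
Let $\omega_n$ be the supremum of the $\lambda_n$-masses of balls of radius $2^{-j}$. By Step 2, $\E\omega_0\to0$ as $j\to\infty$.

For $n\ge1$ put $\beta_n=a_{-n+1}\cdots a_0$, which is $\cF_{-n}$-measurable. By Lemma \ref{sch}(1), there is $C_0$ such that for every $k\ge1$ some $n$ satisfies $|\ell(\beta_n)-k|\le C_0$.

Condition on $\cF_{-n}$ and suppose that this inequality holds. By Step 1, $g_{-n}$ ranges over a bounded part of one coset. Since $\theta_{-n}\in[\beta_n]$, the estimate \eqref{box} shows that the map $g_{-n}\mapsto g_0$ multiplies distances there by a factor $\asymp2^{-k}$. So $g_0$ ranges over $O(1)$ atoms of $\cP_k$.

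Each of these atoms contains at most one atom of $\cP_{k+j}$ with more than half of its $m$-mass. The preimage of that smaller atom has diameter $O(2^{-j})$. So the conditional probability that $k$ is slow is $O(\omega_{-n})$.

Each $n$ serves $O(1)$ values of $k$, and only $n=O(N)$ serve some $k\le N$. The sum in the statement is therefore $O(N\,\E\omega_0)$, with a constant independent of $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
By Corollary \ref{equal}, $h^+=h^-$. If $h=h^-$, then Proposition \ref{atom} gives an atom. So suppose that $h>h^-$.

We always have $H(m,\cP_N)\le3N+O(1)$. Assume, for a contradiction, that there is $\eta\in(0,1/4)$ with
$$H(m,\cP_N)\le(3-4\eta)N\quad\text{for infinitely many $N$.}$$
Choose $j$ by Proposition \ref{slow} with $\eta/10$ in place of $\eta$. Choose $\Omega$ by Lemma \ref{dir}(1) with $\bP(\Omega)\ge1-\eta/5$. Fix a large $L$, and then a much larger $N$ as above. Pick $k\in\{1,\dots,N-L\}$ uniformly, independently of the process. Consider the conditions
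\begin{align}
m(\cP_{k+L}(g_0))&\ge2^{-(3-\eta)L}\,m(\cP_k(g_0)),\label{c1}\\
m(\cP_{k+i}(g_0))&\le2^{1-i/(2j)}\,m(\cP_k(g_0))\qquad(0\le i\le L).\label{c2}
\end{align}

By telescoping, $\sum_kH(m,\cP_{k+L}\mid\cP_k)\le L\,H(m,\cP_N)$. Markov's inequality then shows that \eqref{c1} holds with probability at least $\eta-o(1)$.

If \eqref{c2} fails, then more than half of the levels $k,k+j,\dots,k+(l-1)j$ are slow, for some $l\le L/j$. By the one-sided maximal inequality, the number of such $k$ is at most twice the number of slow levels up to $N$. So \eqref{c2} fails with probability at most $\eta/5+o(1)$.

Thus \eqref{c1}, \eqref{c2} and $\Omega$ hold together with probability at least $\eta/2$. Call a pair $(k,Q)$, with $Q\in\cP_k$, \emph{good} if they hold with conditional probability at least $\eta/4$ given this $k$ and $g_0\in Q$. Good pairs have total probability at least $\eta/4$.

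For a good pair, apply Lemma \ref{super} to the component of $m$ on $Q$. The cells are the images of the atoms of $\cP_{k+L}$, and $A$ is the union of the cells satisfying \eqref{c1} and \eqref{c2}. The measure $\rho$ is the law of $\theta$ conditioned on $\Omega$ and on $g_0\in Q$. Hypotheses (1), (2) and (3) follow from \eqref{c1}, \eqref{c2} and Lemma \ref{dir}(1). They hold with a constant $c$ that does not depend on $L$, $N$, $k$ or $Q$.

We obtain $\e>0$, independent of $L$, such that the good pairs contribute at least $(\eta/4)^2\e$ to $\E\,\cG_L(\sigma_k,\theta)$ on the event $\Omega$. By \eqref{neg}, the remaining contribution is at least $-o(1)$ as $L\to\infty$. Hence
$$\overline\cG_L\ge\eta^2\e/32\quad\text{for all large $L$.}$$
This contradicts Corollary \ref{equal}.
\end{proof}

\section{Rigidity of intersections}\label{s6}

We return to the groups $\Ga=\Ga_2$ and $\Delta<\Ga_1$, and to the set $\cK$, of Section \ref{s3}. The two alternatives of Theorem \ref{class} correspond to the numbers $\sgr$ and $\sex$.

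\subsection*{Common subgroups}

\begin{prop}\label{group}
Consider an ergodic confined process with $h^+>0$. If the law of $z_0$ has an atom $z=\Ga g$, then
$$\delta(\Ga_1\cap g^{-1}\Ga_2g)\ge h^+/\chi.$$
\end{prop}
\begin{proof}
Let $\Delta_z=\Delta\cap g^{-1}\Ga_2g$ be the stabilizer of $z$ in $\Delta$, and let $0<t<h^+/\chi$. Condition on $z_0=z$. By Poincar\'e recurrence and \eqref{smb}, almost surely there are infinitely many $n$ with
$$\ga_n\in\Delta_z\quad\text{and}\quad\bP(\ga_n\mid z_0=z)\le2^{-t\ell(\ga_n)}.$$
By the Borel--Cantelli lemma, the series $\sum_{\ga\in\Delta_z}2^{-t\ell(\ga)}=\sum_{\ga\in\Delta_z}e^{-td(o,\ga o)}$ diverges. Hence $\delta(\Delta_z)\ge t$.
\end{proof}

\subsection*{The expected dimension}

\begin{prop}\label{expected}
Consider an ergodic confined process with $h^+>0$. If the law of $z_0$ has no atom, then $h^+/\chi\le\delta_1+\delta_2-1$.
\end{prop}
\begin{proof}
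By \eqref{step}, $g_0\theta=\lim b_1\cdots b_n\,o$ belongs to $\La_2$. Let $X_N$ record the dyadic arcs of generation $N$ containing $\theta\in\La_1$ and $g_0\theta\in\La_2$. Ahlfors regularity gives
$$H(X_N)\le(\delta_1+\delta_2)N+O(1).$$

Given $X_N$, the element $g_0$ lies within $O(2^{-N})$ of a bounded part of a surface $\{g:g\theta'=y'\}$. This region meets $O(2^{2N})$ atoms of $\cP_N$. By Theorem \ref{class},
$$I(X_N;g_0)\ge H(m,\cP_N)-2N-O(1)=N-o(N).$$
By Lemma \ref{dir}(2), $H(X_N\mid g_0)\ge(h^+/\chi)N-o(N)$. Since $H(X_N)=I(X_N;g_0)+H(X_N\mid g_0)$, the claim follows.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Put $s=\max\{\sex,\sgr\}$, so that $s<1$. Let $s<t\le1$. By Propositions \ref{group} and \ref{expected}, no ergodic confined process has $h^+\ge t\chi$. Proposition \ref{var} gives $Z_n(t)\to0$, and Proposition \ref{cover} gives $\dim_A(\La_1\cap f^{-1}\La_2)\le t$. This proves the upper bound.

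The limit set of $\Ga_1\cap g^{-1}\Ga_2g$ lies in $\La_1\cap g^{-1}\La_2$. The critical exponent of a non-elementary group is the Hausdorff dimension of its conical limit set \cite{BJ}, and the elementary subgroups of $\Ga_1$ have exponent zero. Therefore
\begin{equation}\label{bj}
\delta(\Ga_1\cap g^{-1}\Ga_2g)\le\dim_H(\La_1\cap g^{-1}\La_2).
\end{equation}

Suppose first that $\sgr>\sex$. We claim that $Z_n(\sgr)\not\to0$. Otherwise $Z_n(\sgr)\le\e_0/2$ for some $n$, and then $Z_n(t)\le\e_0$ for some $t<\sgr$. Proposition \ref{cover} and \eqref{bj} would give $\sgr\le t$, a contradiction.

Proposition \ref{var} now provides an ergodic confined process with $h^+/\chi\ge\sgr>\sex$. By Proposition \ref{expected}, the law of $z_0$ has an atom $\Ga g$. By Proposition \ref{group},
\begin{equation}\label{attain}
\delta(\Ga_1\cap g^{-1}\Ga_2g)=\sgr.
\end{equation}
In view of \eqref{bj}, this $g$ attains the bound.

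Suppose next that $s=\sex$. If $s=0$, any $g$ with a non-empty intersection attains the bound. If $s>0$, conjugate the groups so that $\La_1,\La_2\subset\R$. The set $\La_1\times\La_2$ has positive and finite Hausdorff measure in dimension $\delta_1+\delta_2>1$. By Marstrand's theorem \cite{Ma}, almost every line through almost every one of its points meets it in dimension $\delta_1+\delta_2-1$. Such a line of positive slope is the graph of an element of $G$. \qed

\subsection*{Proof of Theorem \ref{rigid}}
By Theorem \ref{main}, the hypothesis implies
$$\sgr\ge\dim_A(\La_1\cap f^{-1}\La_2)>\sex.$$
Take $g$ as in \eqref{attain}. The group $\Ga_1\cap g^{-1}\Ga_2g$ has positive exponent and no parabolic elements, so it is non-elementary. \qed

\subsection*{Proof of Corollary \ref{trans}}
Under the hypothesis, every group $\Ga_1\cap g^{-1}\Ga_2g$ is finite. Hence $\sgr=0$, and Theorem \ref{main} applies when $f$ preserves orientation. If $f$ reverses orientation, conjugate $\Ga_2$ by a reflection and compose $f$ with that reflection. This changes neither the translation lengths nor the set $f^{-1}\La_2$. \qed

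\end{document}
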